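\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}[subsection]
\newtheorem{Prop}[Lem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\vph}{\varphi}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\key}{\operatorname{key}}
\newcommand{\length}{\operatorname{length}}

\begin{document}

\title[Hilbert schemes of plane curve singularities]
{Hilbert schemes of plane curve singularities:\\ Polynomial point counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C05, 14H20, 11S45, 16G20}
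\keywords{Hilbert scheme, plane curve singularity, polynomial count,
cyclic quiver, flag variety}

\begin{abstract}
Let $C$ be a reduced plane curve singularity over a finite field with $q$
elements. We prove that the number of points of each punctual Hilbert scheme
of $C$, and of each of the nested Hilbert schemes considered by Oblomkov,
Rasmussen and Shende, is given by a polynomial in $q$ which depends only on
the equisingularity type of $C$. There is no restriction on the branches or
on the characteristic. Over $\C$ it follows that the Hodge--Deligne
polynomials of these schemes are polynomials in $uv$ and are invariants of
the link. The proof also applies to monogenic orders over $p$-adic fields.
It uses an orthogonality argument resembling the one behind the multiplication formula
of Gei{\ss}, Leclerc and Schr\"oer.
\end{abstract}

\maketitle

\section{Introduction and main result}

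\subsection{Hilbert schemes of a singularity}
Let $C$ be a reduced plane curve singularity over a field $k$, with local
ring $R=k[[x,y]]/(f)$ and maximal ideal $\m$. For $\ell,m\ge 0$ the nested
Hilbert scheme $C^{[\ell,\ell+m]}$ is the projective scheme which
parametrizes the pairs of ideals
\begin{equation}\label{eq:nested}
R\supseteq I\supseteq J\supseteq \m I,\qquad
\length(R/I)=\ell,\qquad \length(I/J)=m.
\end{equation}
For $m=0$ this is the punctual Hilbert scheme of $C$.

For $k=\C$, Oblomkov, Rasmussen and Shende \cite{ORS} conjectured that the
weight polynomials of these schemes compute the triply graded
Khovanov--Rozansky homology of the link of $C$. For finite $k$, Cherednik
\cite{Ch} conjectured that their numbers of points are given by
superpolynomials coming from double affine Hecke algebras; see also
\cite{KTr}. These conjectures make two predictions which concern only the
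Hilbert schemes. The number of points should be a polynomial in $|k|$, and
this polynomial should depend only on the topological type of $C$. The aim of
this paper is to prove both predictions for every $C$.

\subsection{Types}\label{ssec:types}
Let $A$ be a complete regular local ring of dimension two with residue field
$k$, and let $C$ be the curve defined by a reduced non-unit $f\in A$. The
closed points of $C$ and of its strict transforms under repeated point
blow-ups form a rooted tree, whose maximal chains are the branches of $C$. A
point is {\em proximate} to $P$ if it lies on the exceptional curve of $P$ or
on a strict transform of that curve.

The {\em type} of $C$ is the isomorphism class of this tree, together with
the proximity relation and the degrees $[k(P):k]$. Thus curves over different
fields can have the same type. Over $\C$, two singularities have the same
type if and only if they have the same embedded topological type \cite{Wall}.
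If $L$ is a regular curve which is not a component of $C$, the {\em type of
the pair} $(C,L)$ records in addition which points of the tree lie on $L$ or
on its strict transforms.

\subsection{Main result}

\begin{Thm}[Polynomial count]\label{thm1}
For each type $\ft$ and all $\ell,m\ge0$ there is a polynomial
$h^{\ft}_{\ell,m}\in\Z[T]$ such that
\[
\bigl|C^{[\ell,\ell+m]}(k)\bigr|=h^{\ft}_{\ell,m}(|k|)
\]
for every finite field $k$ and every reduced plane curve singularity $C$ of
type $\ft$ over $k$.
\end{Thm}

\begin{Thm}\label{thm2}
Let $C$ be a reduced complex plane curve singularity of type $\ft$. Then the
Hodge--Deligne polynomial of $C^{[\ell,\ell+m]}$ is $h^{\ft}_{\ell,m}(uv)$.
In particular, the generating series of weight polynomials in the
Oblomkov--Rasmussen--Shende conjecture is an invariant of the link of $C$.
\end{Thm}

We deduce both theorems from the following one, in which $A$ need not contain
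a field.

\begin{Thm}\label{thm3}
Let $A$ be a complete regular local ring with regular parameters $x,y$ and
finite residue field $k$ of characteristic $p$, and assume that $p\in xA$.
Let $f$ be a reduced non-unit prime to $x$, and put $R=A/(f)$. Then the
number of pairs \eqref{eq:nested} is the value at $|k|$ of a polynomial in
$\Z[T]$. This polynomial depends only on $\ell$, $m$ and the type of the pair
$(\{f=0\},\{x=0\})$.
\end{Thm}

For example, let $\mathcal O$ be the ring of integers of a non-archimedean
local field, and let $\gamma$ be a regular semisimple matrix over
$\mathcal O$. Theorem~\ref{thm3} applies to each local factor of the order
$\mathcal O[\gamma]$, with $x$ a uniformizer of $\mathcal O$, also when
$\gamma$ is wildly ramified. Yun \cite{Yun} has related the zeta functions of
these orders to orbital integrals for $\mathrm{GL}_n$.

The proof gives a finite procedure for computing the polynomials. We do not
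identify them with link homology or with superpolynomials, so the conjectures
of \cite{ORS,Ch} themselves are not settled here.

\subsection{Earlier work}
The Euler characteristics of the complex schemes $C^{[\ell,\ell+m]}$ are
given by the HOMFLY polynomial. This was conjectured by Oblomkov and Shende
\cite{OS} and proved by Maulik \cite{Mau}. For $x^d=y^n$ with $d,n$ coprime,
a torus action gives cell decompositions \cite{ORS}. Cell decompositions of
compactified Jacobians are known for some further unibranch singularities
\cite{Pi,GMO}.

The closest general result is due to Kivinen and Tsai \cite{KTs}. Using work
of Waldspurger \cite{Wa}, they show in the tamely ramified case that local
compactified Jacobians have polynomial point counts, and they give a formula
for them. This describes the leading term at $t=1$ of the series
$\sum_\ell|C^{[\ell,\ell]}(k)|\,t^\ell$, but not its individual coefficients.
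By \cite{MY,MS} the coefficients involve the perverse filtration on the
cohomology of the Jacobian, and the point count of the Jacobian does not
exclude cancellations between the graded pieces. Purity, as conjectured in
\cite{GKM}, would exclude them. Z.~Chen has announced a proof of purity for
anisotropic affine Springer fibers of $\mathrm{GL}_n$ \cite{Chen}. We neither
use nor prove purity. As far as we know, Theorems~\ref{thm1}--\ref{thm3} were
not known for arbitrary singularities.

\subsection{Orthogonality}
The multiplication formula of Gei{\ss}, Leclerc and Schr\"oer \cite{GLS},
inspired by Caldero and Keller \cite{CK}, rests on the following observation.
The extension classes compatible with given flags form a linear subspace, and
its annihilator is the corresponding subspace for extensions in the opposite
direction \cite[\S2.5]{GLS}. One then counts the non-orthogonal pairs from
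both sides \cite[\S5.6]{GLS}.

A similar argument appears here for framed representations of cyclic quivers. We have
to count flags which are not stable under the arrows, in representations
which are not nilpotent. Orthogonality turns this into a problem about
nilpotent representations, where there are only finitely many orbits. The
result is Proposition~\ref{prop:stable}, which expresses the count in terms
of flags of subrepresentations. These split along direct sums with disjoint
spectra, and this allows us to follow the resolution of $C$.

Several ideas are borrowed. Hilbert schemes are treated as spaces of
lattices containing a vector, as in \cite{Yun,GK}. Moving between filtrations
of increasing slope is the method of the homogeneity theorems for $p$-adic
orbital integrals \cite{Wa,DeB}. For the quiver with one loop, triangular
families like that of \ref{ssec:nilp} come from the study of the enhanced
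nilpotent cone \cite{AH,Tr}. Lemma~\ref{lem:radon} is a form of the finite
Fourier transform, which Lusztig used to change the orientation of a quiver
\cite{Lu}.

\section{Flags in framed representations of cyclic quivers}

\subsection{Flag functions}\label{ssec:flagfn}
Let $k$ be a field with $q$ elements. Fix a set $\Gamma$, a permutation
$\sigma$ of $\Gamma$ and an element $0\in\Gamma$. For a finite-dimensional
$\Gamma$-graded vector space $V$, let $E(V)$ be the vector space of pairs
$(y,v)$, where $y$ is a linear map with $yV_s\subseteq V_{\sigma s}$ for all
$s$, and $v\in V_0$. The group $G(V)=\prod_s\mathrm{GL}(V_s)$ acts on $E(V)$.
We call $X=(V,y,v)$ a {\em framed module}. It is {\em nilpotent} if $y$ is
nilpotent.

A {\em weight datum} $w$ for $V$ assigns to each $s$ a multiset of
$\dim V_s$ real numbers. If we distribute these numbers over a homogeneous
basis $(e_j)$, we obtain a {\em flag of type $w$}:
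\[
F=(F_u)_{u\in\R},\qquad F_u=\langle e_j\mid w_j\ge u\rangle .
\]
For $\eps\in\R$ define
\begin{gather*}
L_\eps(F)=\{(y,v)\in E(V)\mid yF_u\subseteq F_{u+\eps}\text{ for all }u,
\ v\in F_0\},\\
\vph_{w,\eps}=\sum_{F\text{ of type }w}1_{L_\eps(F)}.
\end{gather*}
If $\eps>0$, the function $\vph_{w,\eps}$ is supported on nilpotent framed
modules.

More generally, a {\em flag function} is a sum $\sum_F1_{L(F)}$ over the
flags of a given type, where $L(F)$ is defined by a fixed list of conditions
of the form $yF_u\subseteq F_{u'}$ or $v\in F_u$. The data defining a flag
function do not involve $k$. We put
$(\vph,\vph')=\sum_{e\in E(V)}\vph(e)\vph'(e)$.

\begin{Lem}\label{lem:scalar}
For flag functions $\vph,\vph'$, the number $(\vph,\vph')$ is the value at
$q$ of a polynomial in $\Z[T]$ which does not depend on $k$.
\end{Lem}

\begin{proof}
We have $(\vph,\vph')=\sum_{F,F'}|L(F)\cap L'(F')|$. Any two flags have a
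common adapted homogeneous basis. In this basis $L(F)$ and $L'(F')$ are
coordinate subspaces. Hence the dimension of their intersection depends only
on the relative position of $F$ and $F'$. By the Bruhat decomposition, the
number of pairs in a given relative position is an integer polynomial in $q$.
\end{proof}

Let $\U$ be the ring of fractions $P/Q$ with $P,Q\in\Z[T]$, where $Q$ is
monic and does not vanish at any prime power. It contains $T^{-1}$ and is
stable under the substitutions $T\mapsto T^j$ for $j\ge1$.

\subsection{Nilpotent framed modules}\label{ssec:nilp}
Let $X=(V,y,v)$ be nilpotent and $V\ne0$. We say that $X$ is of the {\em first
kind} if $v\in yV$, and of the {\em second kind} otherwise. Put
\[
\partial X=
\begin{cases}
(yV,\,y,\,v)&\text{if $X$ is of the first kind},\\
(V/\Ker y,\,y,\,v+\Ker y)&\text{if $X$ is of the second kind}.
\end{cases}
\]
In both cases $\partial X$ has dimension $\operatorname{rank}y<\dim V$. The
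{\em code} of $X$ is the list of the dimension vectors and kinds of the
non-zero terms of $X,\partial X,\partial^2X,\ldots$.

\begin{Lem}\label{lem:code}
A nilpotent framed module is determined up to isomorphism by its code. The
set of codes which occur does not depend on $k$.
\end{Lem}

\begin{proof}
Let $X=(V,y,v)$ and $X'=(V',y',v')$ have the same dimension vector. We first
show that every graded isomorphism $\phi\colon yV\to y'V'$ with
$\phi y=y'\phi$ extends to such an isomorphism $V\to V'$.

Choose a graded decomposition $V=yV\oplus D_1\oplus D_2$ such that $yD_2=0$
and $y$ induces a bijection $D_1\to yV/y^2V$. Do the same for $V'$. Then
$D_2$ and $D_2'$ have the same dimension vector. Extend $\phi$ by a graded
isomorphism $D_2\to D'_2$, and by a graded linear map on $D_1$ with
$y'\phi(d)=\phi(yd)$. The extension intertwines $y$ and $y'$. It is
surjective, because its image contains $y'V'\oplus D'_2$ and is mapped by
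$y'$ onto $y'V'/y'^2V'$. This proves the claim. By transposition, every
graded isomorphism $V/\Ker y\to V'/\Ker y'$ intertwining $y$ and $y'$ lifts
to such an isomorphism $V\to V'$.

Now suppose that $X$ and $X'$ are of the same kind and that
$\partial X\cong\partial X'$. For the first kind, the claim gives
$X\cong X'$. For the second kind we may assume that $(V,y)=(V',y')$ and that
$z=v'-v$ lies in $\Ker y$. Since $v,v'\notin yV$, there is a linear form
$\lambda$ which vanishes on $yV$ and on all $V_s$ with $s\neq0$, and
satisfies $\lambda(v)=1$ and $\lambda(v')\ne0$. The map
$e\mapsto e+\lambda(e)z$ commutes with $y$, sends $v$ to $v'$, and has
determinant $\lambda(v')$. So again $X\cong X'$. The first assertion follows
by induction.

The code determines the dimension vectors of all $y^jV$, hence the graded
Jordan type of $y$. Fix a dimension vector, and let $X''=(V'',y'',v'')$ be a
nilpotent framed module of smaller dimension. It is of the form $\partial X$,
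with $X$ of the first kind and of the given dimension vector, if and only if
$V''\cong yV$ for some $(V,y)$ of that dimension vector. For the second kind,
the condition is that $V''\cong V/\Ker y$ for some such $(V,y)$, and that
either $v''\notin y''V''$ or $y$ has a Jordan block of size one in degree
$0$. These conditions involve only graded Jordan types and the kind of $X''$.
The second assertion follows by induction.
\end{proof}

We attach to $X$ an integral weight datum $w(X)$, which depends only on its
code. Let $N=\dim V$. The weights of $X$ are those of $\partial X$, together
with the weight $-N$ on $V/yV$ for the first kind, or the weight $N$ on
$\Ker y$ for the second kind. Put
\[
\psi_X=\vph_{w(X),1}.
\]
Let $\key(X)$ be the sequence consisting of the rank of $y$, the kind of $X$
and then $\key(\partial X)$. The zero module has the empty key. We order keys
lexicographically, with the first kind smaller than the second.

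\begin{Lem}\label{lem:triang}
We have $\psi_X(X)=1$. If $\psi_X(X')\ne0$ and $X'\not\cong X$, then
$\key(X')<\key(X)$.
\end{Lem}

\begin{proof}
Let $X'=(V,y',v')$. The weights of $\partial X$ lie in $[-N+1,N-1]$. If $X$
is of the first kind, it follows that
\[
\psi_X(X')=\sum_W\psi_{\partial X}(W,y',v'),
\]
where $W$ runs over the graded subspaces which contain $y'V+kv'$ and have the
dimension vector of $yV$. If $X$ is of the second kind, then
\[
\psi_X(X')=\sum_W\psi_{\partial X}(V/W,y',v'+W),
\]
where $W$ runs over the graded subspaces of $\Ker y'$ with the dimension
vector of $\Ker y$.

Suppose that $\psi_X(X')\neq0$. In both cases we get
$\operatorname{rank}y'\le\operatorname{rank}y$. If equality holds, the sum
has a single term, with $W=y'V$ or $W=\Ker y'$ respectively. In the first
case $X'$ is then of the first kind. So either $\key(X')<\key(X)$, or $X$ and
$X'$ have the same rank and kind and
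$\psi_X(X')=\psi_{\partial X}(\partial X')$. The last equation also holds for
$X'=X$. We conclude by induction, using Lemma~\ref{lem:code}.
\end{proof}

In the next two propositions $X$ runs over the codes with a given dimension
vector.

\begin{Prop}\label{prop:nilp}
Let $\vph$ be a flag function. There are elements $c_X\in\U$, independent of
$k$, such that
\[
\vph=\sum_Xc_X(q)\,\psi_X
\]
on all nilpotent framed modules.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:triang} the $\psi_X$ form a basis of the space of
$G(V)$-invariant functions supported on nilpotent framed modules. Hence such
an expansion exists for each $k$. Its coefficients solve the linear system
\[
\sum_Xc_X\,(\psi_X,\psi_{X'})=(\vph,\psi_{X'}).
\]
By Lemmas~\ref{lem:scalar} and~\ref{lem:code}, this is the specialization at
$q$ of a square system over $\Z[T]$. Let $\Delta\in\Z[T]$ be its determinant.
By unitriangularity, $\Delta(q)$ is the product of the cardinalities of the
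nilpotent orbits, so $\Delta(q)\ne0$.

It remains to show that $\Delta$ is monic. The stabilizer of $(y,v)$ is the
set of invertible elements in an affine space of endomorphisms of $V$
containing the identity. On this space the determinant is a non-zero
polynomial of degree at most $\dim V$, so it vanishes on a proportion of at
most $\dim V/q$ of the points. The same applies to $G(V)$. Therefore
$\Delta(q)=q^{b(q)}(1+O(1/q))$ with $b(q)\in\Z$, which forces the leading
coefficient of $\Delta$ to be $1$.
\end{proof}

\subsection{Orthogonality}
We identify $E(V^*)$ with the dual of $E(V)$ by the pairing
\[
\langle(y,v),(y',v')\rangle=\operatorname{Tr}({}^ty'\circ y)+v'(v)
=\sum_{i,j}y_{ij}y'_{ij}+\sum_iv_iv'_i .
\]
Here the coordinates refer to a homogeneous basis $(e_j)$ and its dual basis.
Let $F$ be a flag of type $w$ adapted to $(e_j)$. Choose $\eta>0$ not larger
than any of the positive numbers among the $w_j+\eps-w_i$ and the $-w_i$. Let
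$F^*$ be the flag of annihilators in $V^*$, indexed so that $e_j^*$ has
weight $-w_j-\eta$. Then
\begin{equation}\label{eq:perp}
L_\eps(F)^\perp=L_{\eta-\eps}(F^*).
\end{equation}
Indeed, $L_\eps(F)$ is the coordinate subspace which allows $y_{ij}\neq0$ for
$w_i\ge w_j+\eps$ and $v_i\neq0$ for $w_i\ge0$. Its annihilator allows
$y'_{ij}\ne0$ for $w_i<w_j+\eps$ and $v'_i\ne0$ for $w_i<0$. By the choice of
$\eta$, these are the conditions defining the right hand side.

\begin{Lem}\label{lem:radon}
Let $L_1,\ldots,L_h$ be subspaces of a finite-dimensional $k$-vector space.
If $\sum_ic_i1_{L_i}=0$, then $\sum_ic_i|L_i|\,1_{L_i^\perp}=0$ on the dual
space.
\end{Lem}

\begin{proof}
Fix $e$ in the dual space. Give a vector $\xi$ the mass $1$ if it is
orthogonal to $e$, and the mass $-1/(q-1)$ otherwise. If $e\in L_i^\perp$,
the total mass of $L_i$ is $|L_i|$. If not, the vectors of $L_i$ orthogonal
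to $e$ form a hyperplane, and the total mass is $0$. Now sum the given
relation against this mass.
\end{proof}

\begin{Prop}\label{prop:stable}
Let $\eps\le0$. There are elements $c_X\in\U$, independent of $k$, such that
\[
\vph_{w,\eps}=\sum_Xc_X(q)\,\vph_{-w(X)-1,\,0}
\]
on the whole of $E(V)$.
\end{Prop}

\begin{proof}
Since $\eta-\eps>0$, the function $\vph_{-w-\eta,\,\eta-\eps}$ on $E(V^*)$ is
supported on nilpotent framed modules. By Proposition~\ref{prop:nilp} it
equals $\sum_Xc'_X(q)\vph_{w(X),1}$ on all of $E(V^*)$, with $c'_X\in\U$.
This is a linear relation between characteristic functions of subspaces, and
we apply Lemma~\ref{lem:radon} to it.

By \eqref{eq:perp}, the annihilators of the subspaces on the left are the
spaces $L_\eps(F)$. Since $w(X)$ is integral, we may use \eqref{eq:perp} with
$\eta=1$ on the right. The annihilators there are the spaces $L_0(F)$ with
$F$ of type $-w(X)-1$. Within each flag function the cardinality of the
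subspaces is a fixed power of $q$. These powers are absorbed in the $c_X$.
\end{proof}

\section{Chains of lattices}

\subsection{Germs}\label{ssec:germs}
A {\em germ} $\cC$ consists of $A,x,y,f$ as in Theorem~\ref{thm3}. Its type
is the type of the pair $(\{f=0\},\{x=0\})$. Note that $A/(x)\cong k[[y]]$.
Let $K$ be the total ring of fractions of $R$, and $S$ the normalization of
$R$.

A {\em lattice} is a finitely generated $R$-submodule of $K$ which spans $K$.
We put $[M:M']=\length_R(M/M')$ for $M'\subseteq M$, and extend this
additively to all pairs of lattices. Let
\[
\delta=[S:R],\qquad N=[S:xS].
\]
We have $[M:xM]=N$ for every lattice $M$.

Let $v_b$ be the valuation of a branch $b$. The {\em slope} of $b$ is
\[
r_b=\min\{1,\ v_b(y)/v_b(x)\}\in(0,1].
\]
Write $r_b=r=d/n$ in lowest terms and put $u=y^n/x^d$. Then $u$ is integral
on $b$. Let $g$ be the minimal polynomial over $k$ of its residue. For $r<1$
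this residue is non-zero. We denote by $\cC_{r,g}$ the union of all branches
with given $r$ and $g$, and by $R_{r,g}$ its ring.

Choose integers $\alpha,\beta$ with $\alpha n+\beta d=1$, taking
$(\alpha,\beta)=(1,0)$ if $r=1$. Let $\tilde g$ be a lift of $g$ to $A$, and
put $x'=x^\alpha y^\beta$ and $y'=\tilde g(u)$. Then
\begin{equation}\label{eq:toric}
x=x'^{\,n}u^{-\beta},\qquad y=x'^{\,d}u^{\alpha}.
\end{equation}
The ring $R'=R_{r,g}[x',u]$ is the ring of a germ $\cC'_{r,g}$ with parameters
$x',y'$ and residue field of degree $\deg g$ over $k$. We call it a {\em
transform} of $\cC$. It has the same normalization as $\cC_{r,g}$, and
\begin{equation}\label{eq:rank}
N(\cC'_{r,g})=N(\cC_{r,g})/(n\deg g).
\end{equation}
The type of $\cC$ determines $\delta$, $N$, the slopes and degrees attached
to the $\cC_{r,g}$, the type of any union of them, and the types of the
transforms. These standard facts are recalled in \ref{rec:blowup}.

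\subsection{Chains}
A {\em chain} is a decreasing family $\La=(\La_s)_{s\in\R}$ of lattices such
that $\La_{s+1}=x\La_s$, and $\La_{s-\eta}=\La_s$ for each $s$ and small
$\eta>0$. We write $\La_{s+}$ for $\La_{s+\eta}$ with $\eta>0$ small.

The {\em profile} of $\La$ is the function $\nu(s)=[S:\La_s]$. It is encoded
by its sequence of {\em jumps} $a=(a_i)_{i\in\Z}$, where
\[
\nu(s)=\max\{i\mid a_i<s\},\qquad a_i\le a_{i+1},\qquad a_{i+N}=a_i+1.
\]
Any sequence with the last two properties will be called a profile, and we
use $a$ and $\nu$ interchangeably. For $r\in[0,1]$ define
\begin{gather*}
\Ch(a,r)=\{\La\text{ of profile }a\mid y\La_s\subseteq\La_{s+r}
\text{ for all }s,\ \ 1\in\La_0\},\\
Z_\cC(a,r)=Z(a,r)=|\Ch(a,r)|.
\end{gather*}
It is enough to test the condition on $y$ at the jumps. The set $\Ch(a,r)$ is
finite, since $\La_0$ contains $R$ with a given index. It is empty if
$\nu(0)>\delta$.

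Let $\La\in\Ch(a,r)$. The quotient $V_s=\La_s/\La_{s+}$ is a module over
$A/(x)$, hence a $k$-vector space. Its dimension is the number of $i$ with
$a_i=s$. Multiplication by $x$ identifies $V_s$ with $V_{s+1}$.
Multiplication by $y$ and the class of $1$ in $V_0$ therefore define a framed
module $\gr\La$, with $\Gamma=\R/\Z$ and $\sigma(s)=s+r$.

Let $w$ be a weight datum for its dimension vector, and let $\eta>0$ be
small. We denote by $a+\eta w$ the profile obtained by replacing the jumps at
each $s$ by the numbers $s+\eta w_j$, where $w_j$ runs over the weights in
degree $s$.

\begin{Lem}\label{lem:perturb}
Assume that $\eps>0$ if $r=0$, and that $\eps\le0$ if $r=1$. For all $\eta>0$
below a bound depending only on $a,r,w,\eps$, we have
\[
Z(a+\eta w,\ r+\eta\eps)=\sum_{\La\in\Ch(a,r)}\vph_{w,\eps}(\gr\La).
\]
\end{Lem}

\begin{proof}
Choose $\theta>0$ such that $4\theta$ is smaller than every non-zero number
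among the $|a_i|$, $|a_i-a_j|$ and $|a_i+r-a_j|$. Take $\eta$ such that
$\eta(|w_j|+|\eps|)<\theta$ for all $j$ and $r+\eta\eps\in[0,1]$.

A chain $\La'$ of profile $a+\eta w$ determines a chain $\La$ of profile $a$,
with $\La_s=\La'_{s-\theta}$ and $\La_{s+}=\La'_{s+\theta}$ at each jump $s$
of $a$. The remaining members of $\La'$ define a flag $F$ of type $w$, by
\[
F_u\cap V_s=\La'_{s+\eta u}/\La_{s+}\qquad(|\eta u|\le\theta).
\]
At a jump $s'=s+\eta w_j$ of $\La'$, the lattice $\La'_{s'+r+\eta\eps}$ is
the preimage in $\La_{s+r}$ of $F_{w_j+\eps}\cap V_{s+r}$. This also holds if
$V_{s+r}=0$. For the smallest weight in degree $s$ we have
$\La'_{s'}=\La_s$. So the condition on $y$ for $\La'$ implies the one for
$\La$. If the latter holds, then $y\La_{s+}\subseteq\La_{(s+r)+}$, and the
former is equivalent to $yF_u\subseteq F_{u+\eps}$ for all $u$. In the same
way, $1\in\La'_0$ if and only if $1\in\La_0$ and its class lies in $F_0$.

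Conversely, let $\La\in\Ch(a,r)$ and let $F$ be a flag counted by
$\vph_{w,\eps}(\gr\La)$. If $r>0$, the ring $A$ acts on $V_s$ through $k$. If
$r=0$, it acts through $k[[y]]$, and $F$ is $y$-stable because $\eps>0$. In
both cases the preimages of the members of $F$ are lattices, so $(\La,F)$
comes from a unique $\La'$.
\end{proof}

\subsection{Raising the slope}
By a {\em reduction} of $Z(a,r)$ we mean an identity
\[
Z(a,r)=\sum_jc_j(q)\,Z(a^{(j)},r^{(j)}),
\]
where the sum is finite, $c_j\in\U$, and all the data on the right depend
only on $(a,r)$.

\begin{Lem}\label{lem:raise}
For $r\in(0,1]$ there is a reduction of $Z(a,r)$, valid for all germs, in
which every $r^{(j)}$ equals a fraction $\rho\in[r,1]$ with denominator at
most $(N+1)!$.
\end{Lem}

\begin{proof}
A chain of profile $a$ is the same as a periodic flag of lattices, with one
member of index $i$ for each $i$ such that $a_i<a_{i+1}$. The conditions
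defining $\Ch(a,r)$ are inclusions determined by the signs of the numbers
\[
a_i,\qquad a_i-a_j,\qquad a_i+r-a_j\qquad(i,j\in\Z).
\]
Hence $Z$ is constant on each facet of the corresponding locally finite
hyperplane arrangement, in the space with coordinates $a_1,\ldots,a_N,r$.

The closure of the facet containing $(a,r)$ is a compact polytope, on which
the last coordinate lies in $[0,1]$. Let $(a^0,\rho)$ be a vertex where this
coordinate is maximal. It is cut out by $N+1$ independent equations with
coefficients in $\{0,\pm1\}$ and integral constant terms. So the denominator
of $\rho$ is at most $(N+1)!$.

Put $w=a-a^0$ and $\eps=r-\rho\le0$. The points $(a^0+\eta w,\rho+\eta\eps)$
with $0<\eta\le1$ lie in the facet. By Lemma~\ref{lem:perturb},
\[
Z(a,r)=\sum_{\La\in\Ch(a^0,\rho)}\vph_{w,\eps}(\gr\La).
\]
We expand $\vph_{w,\eps}$ by Proposition~\ref{prop:stable} and apply
Lemma~\ref{lem:perturb} to each term. For small $\eta$ this gives
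\[
Z(a,r)=\sum_Xc_X(q)\,Z\bigl(a^0+\eta(-w(X)-1),\ \rho\bigr).\qedhere
\]
\end{proof}

\begin{Lem}\label{lem:nilpstep}
Let $r\in[0,1)$ be rational. There is a reduction of $Z(a,r)$ with all
$r^{(j)}>r$, valid for all germs whose branches all have slope greater than
$r$.
\end{Lem}

\begin{proof}
Write $r=d/n$. The element $y^n/x^d$ has positive valuation on every branch,
so $\gr\La$ is nilpotent for every $\La\in\Ch(a,r)$. Apply
Proposition~\ref{prop:nilp} to the constant function $1=\vph_{0,0}$. By
Lemma~\ref{lem:perturb} we get
$Z(a,r)=\sum_Xc_X(q)Z(a+\eta w(X),r+\eta)$.
\end{proof}

\subsection{Splitting and blowing up}
Let $r=d/n\in(0,1]$ be in lowest terms, and put $u=y^n/x^d$.

\begin{Lem}\label{lem:split}
If some branch has slope smaller than $r$, then $Z_\cC(\nu,r)=0$. Otherwise,
let $\cC_1,\ldots,\cC_h$ be the germs $\cC_{r,g}$ together with the union of
the branches of slope greater than $r$, if there are any. Then
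\[
Z_\cC(\nu,r)=\sum_{\nu_1+\cdots+\nu_h=\nu}\ \prod_{j=1}^hZ_{\cC_j}(\nu_j,r),
\]
where $\nu_j$ runs over the profiles for $\cC_j$ with
$\nu_j(0)\le\delta(\cC_j)$. The sum is finite.
\end{Lem}

\begin{proof}
For $\La\in\Ch(\nu,r)$ we have $u\La_s\subseteq\La_s$. Hence $u\in S$, which
gives the first assertion.

The ring $R[u]$ is finite over the complete local ring $R$, so it is a
product of local rings. Two branches belong to the same factor if and only if
the residues of $u$ on them have the same minimal polynomial. Thus the factors
correspond to $\cC_1,\ldots,\cC_h$. Each $\La_s$ is an $R[u]$-module, so
$\La$ is a direct sum of chains for the $\cC_j$. Profiles add, and the
conditions on $y$ and on $1$ hold if and only if they hold in each summand.

Finally, the jumps of the $\nu_j$ are taken from those of $\nu$, and the
integers $\nu_j(0)$ are bounded above and have a fixed sum. So the sum is
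finite.
\end{proof}

\begin{Lem}\label{lem:blowup}
Put $\nu'(s)=\nu(s/n)/\deg g$. If $\nu'$ is a profile for $\cC'_{r,g}$, then
\[
Z_{\cC_{r,g}}(\nu,r)=Z_{\cC'_{r,g}}(\nu',0).
\]
Otherwise the left hand side is zero.
\end{Lem}

\begin{proof}
Let $\La$ be counted on the left, so that $u\La_s\subseteq\La_s$. If $r<1$,
then $u$ is a unit in the normalization, so $[\La_s:u\La_s]=0$. The
inclusions
\[
y^n\La_s\subseteq y^{n-1}\La_{s+r}\subseteq\cdots\subseteq\La_{s+d}=x^d\La_s
\]
are then equalities. It follows that $y\La_s=\La_{s+r}$ and
$x'\La_s=\La_{s+1/n}$. If $r=1$, the last equation holds because $x'=x$.
Thus $\La'_s=\La_{s/n}$ is a chain of $R'$-lattices. Its profile is $\nu'$,
since lengths over $R_{r,g}$ are $\deg g$ times lengths over $R'$.

Conversely, let $\La'$ be counted on the right. We have $u\in R'$, and $u$ is
a unit of $R'$ if $r<1$. By \eqref{eq:toric} we get $x\La'_s=\La'_{s+n}$ and
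$y\La'_s\subseteq\La'_{s+d}$. So $\La_s=\La'_{ns}$ is counted on the left.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

\subsection{Chains}
We call a number attached to the germs of a given type {\em uniform} if there
is an $H\in\U$ such that it equals $H(|k|)$ for every germ of this type.

\begin{Prop}\label{prop:main}
For every type, every profile $a$ and every $r\in[0,1]$, the number
$Z_\cC(a,r)$ is uniform.
\end{Prop}

\begin{proof}
We use induction on $(N,\delta)$ in the lexicographic order.

If $N=1$, then $R=S$ is a discrete valuation ring with uniformizer $x$. There
is exactly one chain of each profile, and it satisfies
$y\La_s\subseteq\La_{s+1}$. So $Z(a,r)$ is $1$ if $\nu(0)\le0$, and $0$
otherwise.

Let $N>1$. By \eqref{eq:rank} each transform has smaller $N$, unless there is
only one transform and it has $r=1$ and $\deg g=1$. In that case
$R'=R[y/x]$. We have $R'\ne R$, since $y\in xR$ would give $N=[R:xR]=1$. So
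$\delta$ decreases. Thus the induction hypothesis applies to all transforms.
Since $\U$ is stable under $T\mapsto T^{\deg g}$, Lemma~\ref{lem:blowup}
shows that all the numbers $Z_{\cC_{r,g}}(a,r)$ are uniform.

Let $0=\rho_0<\rho_1<\cdots<\rho_e=1$ be the fractions in $[0,1]$ with
denominator at most $(N+1)!$. They include all slopes of branches. Let
$\cC[i]$ be the union of the branches of slope at least $\rho_i$, and
disregard it if it is empty. We prove by descending induction on $i\geq1$
the statement
\[
(*_i)\qquad Z_{\cC[i]}(a,\rho_i)\text{ is uniform for all }a .
\]

Let $0\le i<e$, and assume $(*_j)$ for all $j>i$. For $r>\rho_i$,
Lemma~\ref{lem:raise} reduces $Z_{\cC[i+1]}(a,r)$ to numbers
$Z_{\cC[i+1]}(a',\rho_j)$ with $j>i$. Such a number is uniform by $(*_j)$ if
$\cC[i+1]=\cC[j]$. Otherwise it vanishes by Lemma~\ref{lem:split}. Which case
occurs is determined by the type. Lemma~\ref{lem:nilpstep} then covers
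$r=\rho_i$ as well. Hence
\begin{equation}\label{eq:step}
Z_{\cC[i+1]}(a,r)\text{ is uniform for all $a$ and all $r\in[\rho_i,1]$.}
\end{equation}

For $i\ge1$, Lemma~\ref{lem:split} writes $Z_{\cC[i]}(a,\rho_i)$ as a finite
sum of products, indexed by a set which depends only on $a$ and the type. The
factors are of the form $Z_{\cC_{\rho_i,g}}(a',\rho_i)$ and, if $i<e$, of the
form $Z_{\cC[i+1]}(a',\rho_i)$. All of them are uniform. This proves $(*_e)$
and the inductive step. Finally $\cC[1]=\cC$, so \eqref{eq:step} for $i=0$ is
the assertion of the proposition.
\end{proof}

\subsection{Ideals}\label{ssec:ideals}
By Gorenstein duality, see \ref{rec:dual}, the pairs \eqref{eq:nested}
correspond to the pairs of lattices $M=(R:I)$ and $M'=(R:J)$ with
\[
1\in M\subseteq M',\qquad \m M'\subseteq M,\qquad
[M:R]=\ell,\qquad[M':M]=m.
\]
The lattices $M$ correspond to the elements $\La_s=x^{\lceil s\rceil}M$ of
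$\Ch(a,0)$, where $a$ is the profile $\nu(s)=\delta-\ell+N\lceil s\rceil$.
Given $M$, the map $M'\mapsto xM'/xM$ identifies the possible $M'$ with the
$m$-dimensional subspaces of the kernel of $y$ on $M/xM$. The number of such
subspaces is a flag function $\kappa_m$.

Since $\gr\La$ is nilpotent, Proposition~\ref{prop:nilp} and
Lemma~\ref{lem:perturb} show that the number of pairs \eqref{eq:nested} is
\[
\sum_{\La\in\Ch(a,0)}\kappa_m(\gr\La)
=\sum_Xc_X(q)\,Z(a+\eta w(X),\eta).
\]
By Proposition~\ref{prop:main} it is uniform. Let $H=P/Q\in\U$ be the
corresponding function, with $Q$ monic.

\subsection{Polynomiality}\label{ssec:poly}
Take a germ of the given type, with residue field $k$. Let $k_j/k$ be the
extension of degree $j$, where $j$ is prime to the finitely many degrees
occurring in the type. The unramified extension of $A$ with residue field
$k_j$ gives a germ of the same type. Indeed, blow-ups commute with this base
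change, and above each point of the tree there is exactly one point, of the
same degree.

Hence $H$ takes integer values at infinitely many positive integers. Write
$P=QP_0+P_1$ with $P_0,P_1\in\Z[T]$ and $\deg P_1<\deg Q$. Then $P_1/Q$ is
integral at these integers and tends to zero, so $P_1=0$. Thus $H\in\Z[T]$,
and Theorem~\ref{thm3} is proved.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Finite fields}
Let $\ft^\circ$ be the type of pairs obtained from $\ft$ by marking only the
root. This is the type of $(C,L)$ when $C$ has type $\ft$ and $L$ is
transversal to all branches. Let $h^\ft_{\ell,m}$ be the polynomial which
Theorem~\ref{thm3} attaches to $\ft^\circ$.

Let $C$ have type $\ft$ over a finite field $k$. Choose coordinates such that
$x$ does not divide $f$, and let $h$ be the polynomial attached to
$(C,\{x=0\})$. For large $j$ as in \ref{ssec:poly}, there is a line over
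$k_j$ transversal to all branches of $C$. Therefore
\[
h(|k|^j)=\bigl|C^{[\ell,\ell+m]}(k_j)\bigr|=h^\ft_{\ell,m}(|k|^j)
\]
for infinitely many $j$. So $h=h^\ft_{\ell,m}$, which proves
Theorem~\ref{thm1}.

\subsection{Complex curves}
The scheme $C^{[\ell,\ell+m]}$ is closed in a flag variety of
$\C[x,y]/(x,y)^{\ell+m}$, and depends only on a finite jet of $f$. The type
also depends only on a finite jet. So we may assume that $f$ is a polynomial.

Fix an embedded resolution of the singularity by point blow-ups. Let
$B\subset\C$ be a finitely generated ring containing the coefficients of $f$,
the coordinates of the centers, and the coordinates of the points where the
final strict transform meets the exceptional divisor. We invert in $B$ the
finitely many non-zero elements which express that these points are distinct,
that the multiplicities are the given ones, and that the final intersections
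are transversal.

Then every homomorphism from $B$ to a finite field $k$ gives a singularity of
type $\ft$. By Theorem~\ref{thm1}, the corresponding fiber of the nested
Hilbert scheme over $B$ has $h^\ft_{\ell,m}(|k|)$ points. Theorem~\ref{thm2}
now follows from Katz's theorem, see \ref{rec:katz}.

\section{An example}

Let $N=2$ and assume that all branches have slope $1$. Put $R^+=R[y/x]$. We
count a lattice $M$ containing $1$ with the weight $t^{-[S:M]}$. Let $G$ and
$G^+$ be the resulting series for $R$-lattices and $R^+$-lattices. By
\ref{ssec:ideals}, the series $t^\delta G$ counts the ideals of $R$ by
colength.

For a nilpotent endomorphism $y$ of a plane we have
\[
1=\#\{\text{lines in }\Ker y\}-q\cdot1_{y=0},
\]
which is an identity of the kind used in Lemma~\ref{lem:nilpstep}. Hence
$G=G_1-qG^+$, where $G_1$ counts the flags $M\supset M_1\supset xM$ with
$1\in M$, $yM\subseteq M_1$ and $yM_1\subseteq xM$. These are chains with
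$r=1/2$.

The graded module of such a chain is a nilpotent representation of the cyclic
quiver with two vertices, of dimension vector $(1,1)$. So one of its two
arrows vanishes, which means that $M$ or $M_1$ is an $R^+$-lattice. The first
case contributes $(q+1)G^+$. The second contributes $t(q+1)G^+$ if
$1\in M_1$, and $t(t^{-2}-1)G^+$ if $1\notin M_1$. If $G_2$ counts the flags
for which both cases occur, we obtain
\[
G=(t^{-1}+1+qt)\,G^+-G_2.
\]
For the cusp, the split node and the non-split node we have $R^+=S$ and
$\delta=1$. The series $G^+$ is $1/(1-t)$, $1/(1-t)^2$ and $1/(1-t^2)$, and
$G_2$ is $G^+$, $2G^+$ and $0$, respectively. This gives the familiar series
\[
\frac{1+qt^2}{1-t},\qquad\frac{1-t+qt^2}{(1-t)^2},\qquad
\frac{1+t+qt^2}{1-t^2}.
\]

\section{Recollections}

\subsection{Infinitely near points}\label{rec:blowup}
We refer to \cite{CA} for complex curves and to \cite{Lip} for point blow-ups
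of arbitrary regular local rings of dimension two.

The multiplicities $m_P$ of the strict transforms of a branch are eventually
equal to $1$. They satisfy $m_P=\sum_Q[k(Q):k(P)]\,m_Q$, where $Q$ runs over
the points proximate to $P$. So they are determined by the type. If $m_P$ now
denotes the multiplicity of the whole curve, then
\[
\delta=\sum_P[k(P):k]\binom{m_P}{2},\qquad
N=\sum_{P\text{ on }L}[k(P):k]\,m_P,
\]
where $L=\{x=0\}$.

Blow up the closed point. Then keep blowing up those singular points of the
reduced total transform of $L$ which lie on the strict transform of the
curve. At each such point, the two components of the total transform are
defined by Laurent monomials in $x$ and $y$. Give $L$ the label $0/1$ and the
first exceptional curve the label $1/1$. When the intersection of two curves
with labels $d/n$ and $d'/n'$ is blown up, give the new curve the label
$(d+d')/(n+n')$. The type of the pair tells us which of these curves pass
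through each point, so it determines the labels.

By Euclid's algorithm the process stops. A branch of slope $r=d/n$ ends at a
smooth point of the total transform of $L$, on the curve with label $r$. That
curve has local equation $x'=0$ and coordinate $u=y^n/x^d$, and the point is
given by $g(u)=0$. So the branches through this point are those of
$\cC_{r,g}$. The completed local ring $A'$ at the point has regular parameters
$x',y'$, and $p\in x'A'$. The strict transform of the curve is the germ
$\cC'_{r,g}$. Its tree is the part of the original tree which starts at this
point. The points on $\{x'=0\}$ are those proximate to the center whose
blow-up created the curve with label $r$. This gives the facts stated in
\ref{ssec:germs}.

\subsection{Duality}\label{rec:dual}
The ring $R=A/(f)$ is Gorenstein of dimension one. Hence
$M\mapsto(R:M)=\{z\in K\mid zM\subseteq R\}$ is an involution on the set of
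lattices, which reverses inclusions and preserves the lengths of quotients
\cite{Bass}.

\subsection{Counting points}\label{rec:katz}
Let $Y$ be a separated scheme of finite type over a finitely generated ring
$B\subset\C$. Suppose that $h\in\Z[T]$ satisfies $|Y(k)|=h(|k|)$ for every
homomorphism from $B$ to a finite field $k$. Katz \cite{Ka} proved that the
Hodge--Deligne polynomial of $Y_\C$ is then $h(uv)$.

\end{document}
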